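\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\title{{\bf Lipschitz Maps on Rigid Carnot Groups\\ Are BiLipschitz on a Ball}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{teo}{Theorem}[section]
\newtheorem{co}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{fac}[teo]{Fact}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a Lipschitz map from an open subset of a rigid Carnot group to a
Carnot group of the same Hausdorff dimension, with image of positive measure.
We prove that $F$ is biLipschitz on a ball, and that it is a smooth
diffeomorphism there. Nothing is assumed about injectivity, distortion or the
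sign of the Jacobian. The theorem extends to equiregular sub-Riemannian
manifolds whose tangent groups have only smooth weak contact fields. For Carnot
groups this linear condition is both necessary and sufficient. It follows that
such a manifold looks down on another through an open set exactly when the two
are somewhere smoothly equivalent. We end with two counterexamples.

Primary subject: 53C17
\end{abstract}

\section{Introduction}

David \cite{D} discovered that a Lipschitz map on a cube of $\R^n$ whose image
has positive $n$-dimensional measure must be biLipschitz on some set of positive
measure. Jones \cite{J} refined this to a decomposition into finitely many
biLipschitz pieces and a remainder with small image. Meyerson \cite{M} carried
both results over to Carnot groups that admit a discretization, and Li \cite{Li}
removed that restriction. G.~C. David \cite{GCD} proved a decomposition for a
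class of metric manifolds. On the other hand, Le Donne, Li and Rajala \cite{LLR}
showed that the Heisenberg group has no such theorem for arbitrary metric
targets.

The pieces in these theorems are measurable sets. In Euclidean space and in the
Heisenberg groups they may be forced to have empty interior. These two examples
are unusually flexible, however. A Carnot group is called rigid if its smooth
contact vector fields form a finite-dimensional space, and Kleiner, M\"uller and
Xie \cite{KMX} conjectured that quasiconformal homeomorphisms of rigid groups
are smooth. The closest general results known to us are those of Lelmi
\cite{Le}, for contact diffeomorphisms of rigid groups that are $C^1$ in the
Euclidean sense, and of Capogna and Cowling \cite{CC}, for $1$-quasiconformal
maps. Both concern maps that are already locally invertible. A general Lipschitz
map may collapse open sets, and its Jacobian is only a bounded measurable
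function.

We show that on a rigid group the biLipschitz piece can nevertheless be taken to
be \emph{a ball on which the map is a $C^\infty$ diffeomorphism}. This is
Theorem \ref{main}, proved in the second section. It holds for equiregular
sub-Riemannian manifolds, including those with varying tangent groups, provided
that weak contact fields on the tangent groups are smooth. In \cite{M}, the
question whether one Carnot group looks down on another was reduced to Lie
algebras. For these manifolds, and for maps with open domain, our theorem reduces
it to the classical smooth equivalence problem for distributions.

The third section proves the converse for groups. If a Carnot group has one
nonsmooth weak contact field, then it carries a Lipschitz map with open image
that is smooth on no ball. The fourth section shows that even the biLipschitz
conclusion fails in the Heisenberg groups, and that the domain has to be open.

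The theorem is qualitative. We give no lower bound for the radius of the ball,
and we do not prove smoothness at every point, which the conjecture of
\cite{KMX} would require.

\section{Open BiLipschitz Pieces}

\subsection{Outline}

Sections 2.2 and 2.3 contain definitions and three standard properties of
sub-Riemannian manifolds. Section 2.4 treats the linearized contact equation.
The main theorem is proved in Section 2.5 and applied in Section 2.6.

Let $D$ be the horizontal derivative of $F$ and $J$ its Jacobian. We work near a
point where $J+\eta|D|^2$ is almost as large as possible. Degree theory bounds
averages of $J$ from below, so $D$ has no room to oscillate on any ball where $F$
is close to the extremal linear map. The linearized equation then keeps $F$ close
to that map on smaller balls. The main work is to show that this cycle continues
through all scales without accumulating errors.

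Working where a derivative is nearly maximal is an old device, used for instance
by Preiss \cite{Pr} and by Burago and Kleiner \cite{BK}. Excess decay by
linearization comes from partial regularity theory; see \cite{Ca,Ev}.

\subsection{Definitions}

Let $M$ be a connected smooth sub-Riemannian manifold with bracket generating
distribution $\Delta$ and distance $d_{CC}$. Let $\Delta^j$ be spanned by the
brackets of length at most $j$. We call $M$ \textbf{equiregular} if each
$\Delta^j$ has constant rank. Then $\bigoplus_j\Delta^j_x/\Delta^{j-1}_x$ is the
Lie algebra of a Carnot group $G_x$, the \textbf{tangent group} at $x$. The
Hausdorff dimension of $M$ is
$Q=\sum_j j\operatorname{rank}(\Delta^j/\Delta^{j-1})$, and $H^Q$ denotes
Hausdorff measure. A Carnot group is its own tangent group at every point.

A \textbf{contactomorphism} is a $C^\infty$ diffeomorphism between open sets
that takes one distribution onto the other. Such a map is locally biLipschitz.

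\begin{defi}
A \textbf{weak contact field} on an open subset of a Carnot group $G$ is a vector
field $\xi$ with distributional coefficients such that $[X,\xi]$ is horizontal
for every left-invariant horizontal field $X$. We call $G$ \textbf{hypoelliptic}
if all weak contact fields are smooth. We call $G$ \textbf{rigid} if the smooth
contact fields on each connected open set form a finite-dimensional space.
\end{defi}

Rigid groups are hypoelliptic. Indeed, averages of left translates of a weak
contact field give smooth contact fields that converge to it locally as
distributions, and finite-dimensional spaces are closed.

By \cite{DR,OW}, a Carnot group is rigid exactly when its complexified first
layer contains no $X\ne0$ with $\operatorname{rank}\operatorname{ad}X\le1$. This
includes all free Carnot groups except $\R^n$ and the first Heisenberg group. The
complex Heisenberg group is hypoelliptic without being rigid, since its smooth
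contact fields are holomorphic \cite{RR}.

\subsection{Three basic properties}

Throughout, $M$ and $M'$ are equiregular with the same Hausdorff dimension $Q$,
the set $U\subset M$ is open, and $F:U\to M'$ is Lipschitz. All estimates are
local and are uniform for base points in compact sets.

\subsubsection{Rescaling}

Choose a local frame $X_1,\dots,X_n$ adapted to the flag $(\Delta^j)$. Denote its
weights by $1=w_1\le\dots\le w_n=s$, and let $X_1,\dots,X_m$ be the fields of
weight one. The frame identifies $G_x$ with $\R^n$ in exponential coordinates.
Put
$$\delta_\rho v=(\rho^{w_i}v_i)_i,\qquad B=(-1,1)^n,\qquad B_R=\delta_RB,$$
$$\Theta_x(v)=\exp\Big(\sum v_iX_i\Big)(x),\qquad
\Theta_{x,\rho}=\Theta_x\circ\delta_\rho,\qquad \Bx(x,\rho)=\Theta_{x,\rho}(B).$$
We use the ball--box theorem and the nilpotent approximation in the following
form; see \cite{Be,Je,NSW}.

\medskip\noindent
(i) The set $\Bx(x,\rho)$ lies between the $d_{CC}$-balls about $x$ of radii
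$\rho/C$ and $C\rho$.

\medskip\noindent
(ii) The field $X_i^{x,\rho}=\Theta_{x,\rho}^*(\rho^{w_i}X_i)$ extends smoothly
in $(x,\rho,v)$ to $\rho=0$. There it is the left-invariant field of $G_x$ that
equals $\partial_i$ at the origin.

\medskip
Let $\vol$ be the smooth measure that gives the frame volume one. By (ii), its
density in the chart $\Theta_{x,\rho}$ is $\rho^Q(1+O(\rho))$. By (i), it is
comparable to $H^Q$.

If $y=\Theta_{x,\rho}(v_0)$, then on bounded sets, and with all derivatives,
\begin{equation}\label{trans}
\Theta_{x,\rho}^{-1}\Theta_{y,\rho}(v)
=\exp\Big(\sum v_iX_i^{x,\rho}\Big)(v_0)=v_0\cdot v+O(\rho),
\end{equation}
where the product is that of $G_x$. This transition map and its inverse have the
form $\delta_\rho^{-1}\Phi\delta_\rho$, where $\Phi$ has uniformly bounded
derivatives. By Taylor's theorem, for each $d\geq0$ they are within
$O(\rho^{d+1})$ of polynomial maps of ordinary degree at most $s+d$.

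On $M'$ we use an adapted frame $Y_j$ and the notation $\Theta'$, $G'_y$,
$Y_j^{y,\rho}$. The rescaled maps
$$F_{x,\rho}=(\Theta'_{F(x),\rho})^{-1}\circ F\circ\Theta_{x,\rho}$$
fix the origin. On each $B_R$ they are uniformly bounded and equicontinuous for
small $\rho$.

\subsubsection{Differentiability}

The map $F$ takes integral curves of $X_1,\dots,X_m$ to Lipschitz curves, which
are horizontal. Hence there is a bounded measurable matrix $D=(D_{ji})$, indexed
by horizontal directions, such that
\begin{equation}\label{hor}
X_i^{x,\rho}F_{x,\rho}
=\sum_j(D_{ji}\circ\Theta_{x,\rho})\,Y_j^{F(x),\rho}(F_{x,\rho})\qquad(i\le m),
\end{equation}
both almost everywhere and weakly. Part (a) below is the theorem of Pansu
\cite{P} in its version for manifolds \cite{MM,Vo}. We recall the argument because
we also need (b).

\begin{fac}\label{blow}
(a) At each Lebesgue point $x$ of $D$, the maps $F_{x,\rho}$ converge locally
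uniformly as $\rho\to0$ to a graded homomorphism $DF(x):G_x\to G'_{F(x)}$ with
horizontal block $D(x)$.

(b) Let $A:G_{x_*}\to G'_{F(x_*)}$ be a graded homomorphism with horizontal block
$A_1$. If $x_k\to x_*$, $\rho_k\to0$ and $D\circ\Theta_{x_k,\rho_k}\to A_1$ in
$L^2(B)$, then $F_{x_k,\rho_k}\to A$ uniformly on $\overline B$.
\end{fac}

\begin{proof}
In (a), put $A_1=D(x)$. In either case, a subsequential limit $f$ satisfies
\eqref{hor} with $\rho=0$ and with the constant matrix $A_1$. Thus $f(0)=0$, and
$f(v\cdot te_i)=f(v)\cdot tA_1e_i$ for $i\le m$ along segments in the domain. Any
two points of a connected open set are joined by a chain of such segments. So $f$
is uniquely determined, and in (a) it is a homomorphism.
\end{proof}

\subsubsection{The area inequality}

Since the two Hausdorff dimensions agree, $DF(x)$ is bijective whenever it is
surjective. Put $J(x)=|\det DF(x)|$ in that case, and $J(x)=0$ otherwise.

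\begin{fac}\label{area}
For Borel sets $E$ and Borel functions $\varphi\ge0$,
$$\int_{F(E)}\varphi\,d\vol\le\int_E(\varphi\circ F)\,J\,d\vol .$$
\end{fac}

\begin{proof}
By Fact \ref{blow}(a), for almost every $x$ the upper limit of
$\vol F(\overline{\Bx}(x,\rho))/\vol\Bx(x,\rho)$ as $\rho\to0$ is at most $J(x)$.
Also $F$ maps null sets to null sets. The Vitali covering theorem gives
$\vol F(E)\le\int_EJ$. Apply this to $E\cap\{\varphi\circ F>t\}$ and integrate in
$t$.
\end{proof}

\subsection{The linearized equation}

Fix $x_*\in U$ such that $G=G_{x_*}$ is hypoelliptic, and fix a graded
isomorphism $A:G\to G'_{F(x_*)}$. In our coordinates $A$ is a block diagonal
matrix. Its existence implies that the two frames have the same weights.

Let $\theta^a_{y,\rho}$ be the coframe dual to $Y_a^{y,\rho}$, viewed as row
vectors. For a map $f:B\to\R^n$ set
$$\cC_{x,\rho}(f)=\big(\theta^a_{F(x),\rho}(f)\,X_i^{x,\rho}f\big)_{i\le m<a}.$$
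By \eqref{hor}, $\cC_{x,\rho}(F_{x,\rho})=0$. Let hats denote objects at
$(x,\rho)=(x_*,0)$. The linearization of $\cC_{x_*,0}$ at the map $A$ is
$$\cL u=\big(\hat\theta^a(A)\,\hat X_iu
+(\partial\hat\theta^a(A)u)\,\hat X_iA\big)_{i\le m<a},$$
where $\partial$ is the ordinary derivative of the coefficients. Regard
$\xi=A^{-1}u$ as a vector field on $G$, and put $\vartheta^a=A^*\hat\theta^a$.
Then
\begin{equation}\label{lie}
(\cL u)_{ia}=(L_\xi\vartheta^a)(\hat X_i)=\vartheta^a([\hat X_i,\xi]).
\end{equation}
So $\cL u=0$ exactly when $\xi$ is a weak contact field.

Write $S_Ku=\delta_K\circ u\circ\delta_K^{-1}$, so that
$F_{x,\rho/K}=S_KF_{x,\rho}$. The \textbf{degree} of the monomial map
$v^\alpha e_j$ is $\sum_i\alpha_iw_i-w_j$. The operator $S_K$ multiplies a monomial
of degree $k$ by $K^{-k}$. For an integer $d\ge0$, let $\Pi_d$ be the span of the
monomial maps of degree at most $d$. Let $\cR_d$ be the space of polynomial arrays
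$(r_{ia})$ in which $r_{ia}$ has weighted degree at most $w_a-1+d$.

We write $\|\cdot\|_p$ for the $L^p$ norm on $B$ with normalized Lebesgue measure,
and $\|\cdot\|_*$ for the norm dual to $C^1_c(B)$. The corresponding distances are
$\dist_p$ and $\dist_*$.

\begin{fac}\label{linear}
For each $d$ there is a constant $C_0$ with the following property. Let $K\ge4$,
let $p\in\{1,2\}$, and let $Z\subset L^\infty(B;\R^n)$ be a finite-dimensional
subspace. Then there is $C$ such that, for all $u\in L^p(B;\R^n)$,
$$\dist_p(S_Ku,\Pi_d)\le C_0K^{-d-1}\|u\|_p+2\dist_p(S_Ku,Z)
+C\dist_*(\cL u,\cR_d).$$
\end{fac}

\begin{proof}
First let $u$ be a distribution with $\cL u\in\cR_d$. For a right-invariant field
$R$, formula \eqref{lie} shows that replacing $\xi$ by $[R,\xi]$ replaces $\cL u$
by $R\cL u$. All sufficiently long products of right-invariant fields annihilate
$\cR_d$. By hypoellipticity, such products applied to the coefficients of $\xi$ in
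the left-invariant frame give smooth functions. The right-invariant fields span
the tangent bundle, so $u$ is smooth.

The closed graph theorem now bounds each derivative of such a $u$ on $B_{1/2}$ by
a constant times $\|u\|_1$. Taylor's theorem gives a constant $C_0$, independent
of $K$, with
\begin{equation}\label{taylor}
\dist_p(S_Ku,\Pi_d)\le\tfrac12C_0K^{-d-1}\|u\|_1 .
\end{equation}

Suppose that no $C$ works. Then there are $u_k$ with $\|u_k\|_p=1$ and
$\dist_*(\cL u_k,\cR_d)\to0$ such that
$$\dist_p(S_Ku_k,\Pi_d)\ge C_0K^{-d-1}+2\|S_Ku_k-z_k\|_p,$$
where $z_k$ is a nearest point of $Z$. Pass to a subsequence along which $u_k$
converges weakly to a measure $u$, the $z_k$ converge to some $z$, and
$\|S_Ku_k-z_k\|_p$ converges to some $\beta$. Then $\cL u\in\cR_d$, so $u$ is
smooth, and $\|u\|_1\le1$. Lower semicontinuity gives $\|S_Ku-z\|_p\le\beta$.
Hence $\limsup\|S_Ku_k-S_Ku\|_p\le2\beta$. Together with \eqref{taylor}, this
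contradicts the choice of $u_k$.
\end{proof}

\subsection{Proof of main theorem}

\begin{teo}\label{main}
Let $M$ and $M'$ be equiregular sub-Riemannian manifolds of the same Hausdorff
dimension $Q$, and suppose that every tangent group of $M$ is hypoelliptic. Let
$U\subset M$ be open and let $F:U\to M'$ be Lipschitz, with $H^Q(F(U))>0$. Then
there is a ball in $U$ on which $F$ is biLipschitz and is a contactomorphism onto
an open subset of $M'$.
\end{teo}

We keep $x_*$, $A$ and $d$ as in Section 2.4, and we write $A_1$ for the
horizontal block of $A$. Matrices carry the Hilbert--Schmidt norm. Let
$P_{x,\rho}$ be the $L^2(B)$-orthogonal projection of $F_{x,\rho}$ onto $\Pi_d$,
and define
$$E_p(x,\rho)=\|F_{x,\rho}-P_{x,\rho}\|_p,\qquad
V(x,\rho)=\|D\circ\Theta_{x,\rho}-A_1\|_2^2,$$
$$\tau(x,\rho)=\dist_*\big(\cC_{x,\rho}(P_{x,\rho}),\cR_d\big).$$
The polynomials $P_{x,\rho}$ and the numbers $E_p$ are uniformly bounded and
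continuous in $x$. The projection is bounded on $L^1$, so $E_p$ is comparable to
$\dist_p(F_{x,\rho},\Pi_d)$ for $p=1,2$. For a function $h$ on $M$, let
$\cA_\rho h(x)$ be the mean of $h\circ\Theta_{x,\rho}$ over $B_2$.

Call $(x,\rho)$ \textbf{$\epsilon$-good} if $d_{CC}(x,x_*)$, $\rho$ and
$V(x,\rho)$ are all at most $\epsilon$. We write $o(1)$ for a quantity that tends
to zero with $\epsilon$, uniformly over $\epsilon$-good pairs. By Fact
\ref{blow}(b),
\begin{equation}\label{close}
F_{x,\rho}=A+o(1)\ \text{ uniformly on }\overline B,\qquad P_{x,\rho}=A+o(1).
\end{equation}

The first proposition compares the excess $E_p$ at three consecutive scales.

\begin{prop}\label{three}
There is $C_1$ such that, for every $K\ge4$, there are $\epsilon,C>0$ with the
following property. If $(x,\rho)$ is $\epsilon$-good and $r=\rho/K$, then for
$p=1,2$,
\begin{align*}
E_p(x,r)\le{}&C_1K^{-d-1}E_p(x,\rho)
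+C_1K^{-1}\big(\cA_r[E_p(\cdot,r/K)^p](x)\big)^{1/p}\\
&+C\big(E_2(x,\rho)V(x,\rho)^{1/2}+\tau(x,\rho)+\rho^{d+1}\big).
\end{align*}
For $p=2$ the term $E_2V^{1/2}$ may be omitted.
\end{prop}

\begin{proof}
Write $f=F_{x,\rho}$, $P=P_{x,\rho}$ and $u=f-P$. We estimate the last two terms
of Fact \ref{linear}.

\textbf{Step 1.} Suppressing indices, we have
$$-\cC(P)=\cC(f)-\cC(P)=\theta(P)Xu+(\theta(f)-\theta(P))Xf.$$
By \eqref{close} and integration by parts,
$$\|\theta(P)Xu-\hat\theta(A)\hat Xu\|_*=o(1)\|u\|_1.$$
Pointwise, $\theta(f)-\theta(P)=\partial\hat\theta(A)u+o(1)|u|$. Since $A$ is a
homomorphism, \eqref{hor} gives
$$Xf=\hat XA+O(|D\circ\Theta_{x,\rho}-A_1|)+o(1).$$
The Cauchy--Schwarz inequality therefore yields
\begin{equation}\label{err}
\dist_*(\cL u,\cR_d)\le o(1)\|u\|_1+C\|u\|_2V(x,\rho)^{1/2}+\tau(x,\rho).
\end{equation}

\textbf{Step 2.} Use the Carnot--Carath\'eodory metric of $G$ on $\R^n$. Choose
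$c>0$ so that the ball of radius $2c$ about $0$ lies in $B_{1/2}$ and the
$c$-neighborhood of $B$ lies in $B_2$. Cover $B$ by the balls $O_l$ of radius
$c/K$ centered at a maximal $c/K$-separated subset of $B$. Their overlap is
bounded independently of $K$, and their volumes are comparable to $K^{-Q}$.
Partition $B$ into Borel sets $O_l'\subset O_l$.

For each $l$, choose $v_0\in O_l$ at which $E_p(\Theta_{x,r}(\cdot),r/K)^p$ is at
most its mean over $O_l$. Put
$$y=\Theta_{x,r}(v_0),\qquad T=\Theta_{y,r}^{-1}\Theta_{x,r},\qquad
T'=(\Theta'_{F(x),r})^{-1}\Theta'_{F(y),r}.$$
By \eqref{trans}, $T(O_l)\subset B_{1/K}$ once $\epsilon$ is small in terms of
$K$. On $O_l$ we have
$$F_{x,r}=T'\circ\delta_{1/K}\circ F_{y,r/K}\circ\delta_K\circ T.$$
Let $g_l$ be the same composition with $P_{y,r/K}$ in place of $F_{y,r/K}$. The
Jacobian of $T$ is close to one. On the relevant bounded set,
$T'\circ\delta_{1/K}$ has Euclidean Lipschitz constant at most $C'/K$, with $C'$
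independent of $K$. After enlarging $C'$, we obtain
$$\int_{O_l}|F_{x,r}-g_l|^p\le C'K^{-p}K^{-Q}E_p(y,r/K)^p.$$
By the remark after \eqref{trans}, $g_l$ is within $Cr^{d+1}$ of a polynomial
whose ordinary degree is bounded in terms of $s$ and $d$.

Let $Z\supset\Pi_d$ consist of the maps that are polynomials of such bounded degree
on each $O_l'$. This space does not depend on $(x,\rho)$. Since
$S_Ku=F_{x,r}-S_KP$, summing over $l$ gives
\begin{equation}\label{small}
\dist_p(S_Ku,Z)\le C''K^{-1}\big(\cA_r[E_p(\cdot,r/K)^p](x)\big)^{1/p}+Cr^{d+1},
\end{equation}
with $C''$ independent of $K$.

Insert \eqref{err} and \eqref{small} in Fact \ref{linear}. For small $\epsilon$
the contribution of $o(1)\|u\|_1$ is at most $K^{-d-1}\|u\|_p$. When $p=2$, so is
that of $\|u\|_2V^{1/2}$.
\end{proof}

We also need to estimate $\tau$. Expand the coefficients of $X_i^{x,\rho}$ and
$\theta^a_{F(x),\rho}$ in powers of $\rho$. The $\rho^l$ term in the $k$th
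coefficient of $X_i^{x,\rho}$ is a polynomial of weight $w_k-w_i+l$. In the $k$th
coefficient of $\theta^a_{F(x),\rho}$ it has weight $w_a-w_k+l$. Let $P^{(k)}$ be
the part of $P=P_{x,\rho}$ of degree $k$. Up to $O(\rho^{d+1})$, the entry
$\cC_{x,\rho}(P)_{ia}$ is then a finite sum of terms, each of which has
\begin{equation}\label{terms}
\text{size }O\big(\rho^l|P^{(k_1)}|\cdots|P^{(k_t)}|\big)
\quad\text{and weight }w_a-1+l+k_1+\dots+k_t .
\end{equation}
In particular, $\tau(x,\rho)\le C\rho$ when $d=0$.

For the next two propositions we take $d=0$. The derivative of a map in $\Pi_0$ is
block triangular, with constant diagonal blocks. Let $\Lambda(x,\rho)$ be the block
diagonal part of the derivative of $P_{x,\rho}$. This part is unchanged by $S_K$,
and $P_{x,\rho/K}-S_KP_{x,\rho}$ is the projection of
$S_K(F_{x,\rho}-P_{x,\rho})$. Hence
\begin{equation}\label{drift}
|\Lambda(x,\rho/K)-\Lambda(x,\rho)|\le C_KE_1(x,\rho).
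\end{equation}

Now assume that $A$ is \textbf{extremal} in the following sense. There are
$\eta>0$ and an open set $U_0\subset U$ such that
\begin{equation}\label{ext}
J+\eta|D|^2\le|\det A|+\eta|A_1|^2\quad\text{almost everywhere in }U_0,
\end{equation}
and there are Lebesgue points $x_k\in U_0$ of $D$ with $x_k\to x_*$ and
$DF(x_k)\to A$.

\begin{prop}\label{cacc}
Let $A$ be extremal and let $K\ge4$. There are $\epsilon,C>0$ such that, if
$(x,\rho)$ is $\epsilon$-good and $\Bx(x,\rho)\subset U_0$, then
$$V(x,\rho/K)\le C\big(|\Lambda(x,\rho)-A|+E_1(x,\rho)+\rho\big).$$
\end{prop}

\begin{proof}
Write $f,P,\Lambda,E_1$ for the objects at $(x,\rho)$, and read $D$ and $J$ in the
chart $\Theta_{x,\rho}$. Fix a smooth $\varphi\ge0$ that is supported in
$A(B_{3/4})$ and equals one on $A(B_{2/3})$. Put $\chi=\varphi\circ P$ on $B$.

For small $\epsilon$, \eqref{close} shows that $\chi$ has compact support in $B$
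and equals one on $B_{1/2}$. It also shows that $P$ is a diffeomorphism on $B$,
and, by the Brouwer degree, that both $P(B)$ and $f(B)$ contain the support of
$\varphi$. The Jacobian of $P$ is the constant $\det\Lambda$. So Fact \ref{area}
gives
$$|\det\Lambda|\int_B\chi=\int\varphi\le\int_B(\varphi\circ f)J+C\rho
\le\int_B\chi J+C(E_1+\rho).$$

For $i,j\le m$ we have $X_i^{x,\rho}f_j=D_{ji}+O(\rho)$ and
$X_i^{x,\rho}P_j=\Lambda_{ji}+O(\rho)$. Integration by parts gives
$$\Big|\int_B\chi\,(D_{ji}-\Lambda_{ji})\Big|\le C(E_1+\rho).$$

Finally, \eqref{ext} can be rewritten as
$$\eta|D-A_1|^2\le|\det A|-J-2\eta\langle A_1,D-A_1\rangle .$$
Multiply by $\chi$, integrate, and use the two preceding estimates.
\end{proof}

\begin{prop}\label{cont}
If $A$ is extremal, then there is a ball in $U_0$ on which $D$ has a continuous
representative and $DF$ is everywhere invertible.
\end{prop}

\begin{proof}
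We first fix a large $K\ge2^{12}$. With $b=C_1/K$, we require $4b\le2^{-12}$ and
$16bC_2\le1$, where $C_2$ is the geometric constant of Step 2 below. We then fix
$\epsilon$ for which Propositions \ref{three} and \ref{cacc} both hold. The
constants $C$ may depend on these choices, but not on the parameters
$\sigma,j_0,x_0,r$ that follow.

Let $0<\sigma\le\epsilon$, and let $\nu$ be the largest integer with
$K^{Q\nu}\sigma\le\epsilon$. Thus $\nu\to\infty$ as $\sigma\to0$. Let $x_0\in U_0$
be close to $x_*$. Let $r\le\min(1,\epsilon)$ be so small that all points and boxes
used below lie in $U_0$ and within $\epsilon$ of $x_*$. Set
$$\rho_j=rK^{-j},\qquad\Omega_N=\{x:d_{CC}(x,x_0)<r(1+2^{-N})\}.$$
We shall prove by induction the statement
\begin{equation}\tag{$I_N$}
V(x,\rho_j)\le\sigma\quad\text{for all }x\in\Omega_N\text{ and }0\le j\le N.
\end{equation}
The key claim is that, for all sufficiently large $N\ge\nu$, the statement $(I_N)$
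implies
\begin{equation}\label{claim}
E_1(x,\rho_j)\le C\big(\sigma2^{j-N-\nu}+2^{-N}\big)
\qquad(x\in\Omega_{N+1},\ N/2\le j\le N).
\end{equation}
The difficulty is that $(I_N)$ allows pairs at much smaller scales to be bad.
Steps 1 and 2 prove \eqref{claim} by averaging over those pairs.

\textbf{Step 1.} Assume $(I_N)$. Put $\lambda_k=\min(1,2^{k-N-\nu})$ and
$$h_k(x)=E_1(x,\rho_k)+\lambda_k^{-1}E_2(x,\rho_k)^2.$$
Since $\lambda_k\ge4^{-N}$, we have $h_k\le C4^N$. We show that, for all
$x\in\Omega_N$ and $k\ge1$,
\begin{equation}\label{rec}
h_k(x)\le2b\,h_{k-1}(x)+2b\,\cA_{\rho_k}h_{k+1}(x)
+C\lambda_kV(x,\rho_{k-1})+C4^N\rho_k .
\end{equation}

Suppose first that $V(x,\rho_{k-1})\le\epsilon$. Square the case $p=2$ of
Proposition \ref{three} and use $3b^2\le b$. This gives
$$E_2(x,\rho_k)^2\le bE_2(x,\rho_{k-1})^2
+b\,\cA_{\rho_k}[E_2(\cdot,\rho_{k+1})^2](x)+C\rho_k.$$
In the case $p=1$, use
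$CE_2V^{1/2}\le b\lambda_{k-1}^{-1}E_2^2+C'\lambda_{k-1}V$. Add $\lambda_k^{-1}$
times the first inequality to the second. Since
$\lambda_{k-1}\le\lambda_k$ and $\lambda_{k+1}\le2\lambda_k$, we get \eqref{rec}.

Suppose instead that $V(x,\rho_{k-1})>\epsilon$. Because
$V(x,\rho_{N+i})\le K^{Qi}\sigma$ for $i\ge0$, this forces $k-1>N+\nu$. Then
$\lambda_k=1$ and $h_k(x)\le C\le C\epsilon^{-1}V(x,\rho_{k-1})$. So \eqref{rec}
holds in this case too.

\textbf{Step 2.} Start from $x\in\Omega_{N+1}$ and $N/2\le j\le N$, and substitute
\eqref{rec} into itself to depth $\lfloor N/4\rfloor$. The resulting terms are
indexed by words in two moves. One move passes from level $k$ to level $k-1$ and
keeps the point. The other passes from level $k$ to level $k+1$ and averages the
point by $\cA_{\rho_k}$. All levels reached are at least $N/4$. Thus the point moves
in total by at most $CNrK^{-N/4}$, which is less than $r2^{-N-2}$ for large $N$. So
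it stays in $\Omega_N$, and the substitutions are legitimate.

Consider a word of length $l$ that ends at level $k$. We assert that the
corresponding average of $V(\cdot,\rho_{k-1})$ is at most $C_2^{l+1}\sigma$, with
$C_2$ independent of $K$. If $k-1\le N$, this follows from $(I_N)$.

Otherwise, condition on the point $z$ from which the word makes its last move from
level $N$ to level $N+1$. After this move the point has density at most
$C'\rho_N^{-Q}$ with respect to $\vol$. Here and in the rest of this paragraph, $C'$
depends only on the ball--box and volume estimates. The kernel of $\cA_\rho$ is at
most $C'\rho^{-Q}$ and is supported at distance at most $C'\rho$. Hence each later
averaging multiplies the supremum of the density by at most $C'$, and moves the point
by at most $C'\rho_N$. The function $V(\cdot,\rho_{k-1})$ is one more average of this
type, applied to $|D-A_1|^2$. The quantity in question is therefore at most
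$$(C')^{l+1}\rho_N^{-Q}\int_{d_{CC}(\cdot,z)\le C'(l+1)\rho_N}|D-A_1|^2\,d\vol .$$
For large $N$ the domain of integration lies in $\Omega_N$. It is covered by
$C'(l+1)^Q$ boxes of radius $\rho_N$ centered in it. Applying $(I_N)$ to these boxes
proves the assertion.

There are $2^l$ words of length $l$, and $\lambda_k\le2^l\lambda_j$ for each of them.
Consequently
$$h_j(x)\le C\sigma\lambda_j\sum_{l\ge0}(8bC_2)^l+C4^NK^{-N/4}
+C4^N(4b)^{\lfloor N/4\rfloor}\le C\sigma\lambda_j+C2^{-N}.$$
This proves \eqref{claim}.

\textbf{Step 3.} Take $j_0$ so large that \eqref{claim} is available for all
$N\ge2j_0$. Suppose that $(I_{N'})$ holds for $2j_0\le N'\le N$, and let
$x\in\Omega_{N+1}$. For $j_0\le j\le N/2$, use \eqref{claim} with $2j$ in place of
$N$. It gives
\begin{equation}\label{geom}
E_1(x,\rho_j)\le C2^{-j}.
\end{equation}
For $N/2<j\le N$, use \eqref{claim} as it stands. Summing, we find
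$$\sum_{j=j_0}^NE_1(x,\rho_j)\le C(2^{-j_0}+2^{-\nu}\sigma).$$
Now \eqref{drift} and Proposition \ref{cacc} give
\begin{equation}\label{close2}
V(x,\rho_{N+1})\le C\big(|\Lambda(x,\rho_{j_0})-A|+2^{-j_0}+2^{-\nu}\sigma\big).
\end{equation}

We can now choose the parameters. First take $\sigma$ so small that
$C2^{-\nu}\le1/3$ in \eqref{close2}. Next take $j_0$ so large that also
$C2^{-j_0}\le\sigma/3$. Finally take for $x_0$ a Lebesgue point with $(x_0,DF(x_0))$
very close to $(x_*,A)$, and then take $r$ very small. This makes $V(x,\rho_j)$ as
small as we please for all $x\in\Omega_0$ and $j\le2j_0$. In particular we can
arrange $(I_{2j_0})$ and, by \eqref{close}, the bound
$C|\Lambda(x,\rho_{j_0})-A|\le\sigma/3$ on $\Omega_0$. Then \eqref{close2} gives
$(I_{N+1})$, and the induction is complete.

It follows that \eqref{geom} holds for all $j\ge j_0$ on the ball of radius $r$
about $x_0$. By \eqref{drift}, the continuous functions $\Lambda(\cdot,\rho_j)$
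converge uniformly there. By Fact \ref{blow}(a), the limit equals $DF$ at Lebesgue
points. So $D$ has a continuous representative, for which every point is a Lebesgue
point, and $DF$ is continuous. It is invertible at $x_0$, and hence on a smaller
ball.
\end{proof}

\begin{prop}\label{smooth}
Suppose that the tangent groups of $M$ are hypoelliptic. If $D$ is continuous and
$DF$ is invertible on an open set, then $F$ is $C^\infty$ on that set.
\end{prop}

\begin{proof}
Let $x_*$ be any point of the set and put $A=DF(x_*)$. For each $\epsilon$, all
pairs $(x,\rho)$ sufficiently near $(x_*,0)$ are $\epsilon$-good. Write $E^d$ for
the excess $E_2$ relative to $\Pi_d$. We prove by induction on $d$ that, for every
$0<\gamma<d+1$,
\begin{equation}\label{camp}
E^d(x,\rho)\le C\rho^\gamma\quad\text{for $(x,\rho)$ near $(x_*,0)$.}
\end{equation}

\textbf{Step 1.} We show that $\tau\le C\rho^\gamma$. This is known for $d=0$. Let
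$d\ge1$ and let $\beta>0$ be small. By the inductive hypothesis,
$E^d\le E^{d-1}\le C\rho^{d-\beta}$. As in \eqref{drift}, this gives
$$|P^{(k)}_{x,\rho/2}-2^{-k}P^{(k)}_{x,\rho}|\le C\rho^{d-\beta}.$$
Iterating from a fixed scale, we obtain
\begin{equation}\label{coef}
|P^{(k)}_{x,\rho}|\le C\rho^{k-\beta}\qquad(1\le k\le d).
\end{equation}
The parts of degree $k\le0$ are bounded. A term of \eqref{terms} that is not in
$\cR_d$ has $l+k_1+\dots+k_t\ge d+1$, so its size is $O(\rho^{d+1-t\beta})$. The
number $t$ is bounded, so we may take $\beta$ small enough to get
$\tau\le C\rho^\gamma$.

\textbf{Step 2.} Choose $K$ with $C_1K^{\gamma-d-1}+C_1K^{-1}\le1/2$. For a small
$r$, put $\rho_j=rK^{-j}$, $h_j=E^d(\cdot,\rho_j)$ and $t(x)=r-d_{CC}(x,x_*)$. If
$t(x)>0$ and $j\ge1$, Proposition \ref{three} gives
$$h_j(x)\le C_1K^{-d-1}h_{j-1}(x)
+C_1K^{-1}\sup_{d_{CC}(x,y)\le C_3\rho_j}h_{j+1}(y)+C\rho_j^\gamma .$$
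For $\zeta>0$, let $\Sigma$ be the supremum of the ratios
$$\frac{h_j(x)}{(\rho_j/t(x))^\gamma+\zeta}\qquad(t(x)>0,\ j\ge0).$$
It is finite because the $h_j$ are uniformly bounded. If $j=0$ or
$t(x)\le2C_3\rho_j$, the ratio is at most $C$. Otherwise $t(y)\ge t(x)/2$ for the
points $y$ above, and the ratio is at most $\Sigma/2+C$. Thus $\Sigma\le2C$,
independently of $\zeta$. Letting $\zeta\to0$ proves \eqref{camp} at the scales
$\rho_j$, and hence at all small scales.

\textbf{Step 3.} Fix an integer $q$, and take $d$ with $2d\ge s(n+2q+1)$. Use fixed
smooth coordinates near $x_*$ and $F(x_*)$. On $\Bx(x,\rho)$ define
$$g=\Theta'_{F(x)}\circ\delta_\rho P_{x,\rho}\delta_\rho^{-1}\circ\Theta_x^{-1}.$$
By \eqref{camp}, the integral of $|F-g|^2$ over this box is at most $C\rho^{2d}$. By
\eqref{coef}, the coefficients of $\delta_\rho P_{x,\rho}\delta_\rho^{-1}$ are
$O(\rho^{-\beta})$ for any prescribed $\beta>0$. So we may assume that the
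derivatives of $g$ of order $q+1$ are $O(\rho^{-1/2})$.

The box contains the Euclidean ball about $x$ of radius $a=c\rho^s$. On this ball,
the mean square difference between $F$ and the Taylor polynomial of $g$ of order $q$
is at most $Ca^{2q+1}$. This holds for all $x$ near $x_*$ and all small $a$. By
Campanato's characterization of H\"older spaces \cite{Ca}, $F$ is $C^{q,1/2}$ near
$x_*$. Both $q$ and $x_*$ were arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By countable subadditivity there is an open set $U_0$, with compact closure in $U$,
such that $H^Q(F(U_0))>0$ and adapted frames exist near $\overline{U_0}$ and near
its image. By Fact \ref{area}, the essential supremum $J_0$ of $J$ on $U_0$ is
positive. Choose $\eta>0$ with $\eta|D|^2\le J_0/2$ almost everywhere on $U_0$.

Take Lebesgue points $x_k\in U_0$ at which $J+\eta|D|^2$ tends to its essential
supremum over $U_0$. After passing to a subsequence, $x_k\to x_*\in U$, and $DF(x_k)$
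converges to a graded homomorphism $A:G_{x_*}\to G'_{F(x_*)}$. We have
$|\det A|\ge J_0/2$, so $A$ is an isomorphism, and it is extremal. By Propositions
\ref{cont} and \ref{smooth}, $F$ is smooth on a ball on which $DF$ is invertible.

Let $x$ lie in this ball. Since $F_{x,\rho}\to DF(x)$, the Taylor series of
$(\Theta'_{F(x)})^{-1}F\Theta_x$ has no terms of negative degree, and its part of
degree zero is $DF(x)$. So the ordinary differential of $F$ at $x$ is block
triangular with diagonal $DF(x)$. It is therefore invertible and takes $\Delta_x$
onto the horizontal space of $M'$. The inverse function theorem completes the proof.
\end{proof}

\subsection{Consequences}

In the first two corollaries, $M$ and $M'$ are as in Theorem \ref{main}.

\begin{co}
Let $F:U\to M'$ be any Lipschitz map on an open subset of $M$. Let $\Omega$ be the
open set of points near which $F$ is a contactomorphism. Then
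$H^Q(F(U\setminus\overline\Omega))=0$. In particular, $H^Q(F(U))=0$ if $F$ is
injective on no ball, or if $DF$ fails to be invertible on a dense set.
\end{co}

\begin{proof}
Apply the theorem on the open set $U\setminus\overline\Omega$.
\end{proof}

\begin{co}\label{look}
There is a Lipschitz map from an open subset of $M$ onto a set of positive
$H^Q$-measure in $M'$ if and only if some nonempty open subsets of $M$ and $M'$ are
contactomorphic. In that case there is also such a map from $M'$ to $M$.
\end{co}

\begin{proof}
One implication is the theorem. The rest holds because contactomorphisms are locally
biLipschitz.
\end{proof}

\begin{co}
Let $G$ be a rigid Carnot group and let $H$ be a Carnot group of the same Hausdorff
dimension. Every Lipschitz map from an open subset of $G$ to $H$ with image of
positive measure is a biLipschitz contactomorphism on some ball.
\end{co}

\section{Necessity of Hypoellipticity}

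For groups, the hypothesis of Theorem \ref{main} cannot be weakened.

\begin{teo}
A Carnot group $G$ is hypoelliptic if and only if every Lipschitz map from an open
subset of $G$ to $G$ with image of positive measure is $C^\infty$ on some ball.
\end{teo}

\begin{proof}
One direction is Theorem \ref{main}. For the other, let $\xi_0$ be a weak contact
field that is not smooth near some point.

\textbf{Step 1.} Let $\mathcal E$ be the sum of the squares of a basis of
right-invariant fields. It is elliptic. For large $q$, cut off a local fundamental
solution of $\mathcal E^q$. This gives a function $e$, supported as near the identity
as we wish and with any prescribed finite number of continuous derivatives, such that
$\mathcal E^qe$ is the Dirac mass plus a smooth function.

Let $\xi_1=e*\xi_0$, where the convolution acts on coefficients in the left-invariant
frame. This is a superposition of left translates of $\xi_0$, so it is a contact
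field. Since $\xi_0$ locally has finite order, $\xi_1$ is $C^2$ for large $q$. But
$\mathcal E^q\xi_1-\xi_0$ is smooth, so $\xi_1$ is not. Thus there are an integer $k$
and a point in no neighborhood of which $\xi_1$ is $C^k$.

\textbf{Step 2.} Let $\mathcal X$ be the Banach space of $C^2$ contact fields on $B_2$
with bounded derivatives up to order two. For a ball $O\subset B_2$, consider the
fields in $\mathcal X$ that are $C^k$ on $O$ with bounded derivatives. Translating and
dilating $\xi_1$ shows that they form a proper subspace. This subspace is the
continuous image of a Banach space, so it is meager. Letting $O$ run through a
countable base, we find $\xi\in\mathcal X$ that is $C^k$ on no ball.

\textbf{Step 3.} For small $|t|$, the flow $\phi_t$ of $\xi$ is defined on $B$. It
consists of $C^2$ diffeomorphisms that preserve the horizontal distribution. On a
fixed smaller ball these maps are Lipschitz and have open image.

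Suppose that each of them is smooth on some ball. By Baire's theorem there are a ball
$O$ and an interval $[a,b]$, with $a<b$, such that the $\phi_t$ with $t\in[a,b]$ are
bounded in $C^{k+1,1}(O)$. Since $\partial_t\phi_t=(d\phi_t)\xi$, we have
$$\phi_b-\phi_a=\Big(\int_a^bd\phi_t\,dt\Big)\xi\quad\text{on }O.$$
The matrix in parentheses is $C^k$, and it is invertible once $b$ is moved close to
$a$. Hence $\xi$ is $C^k$ on $O$, a contradiction.
\end{proof}

\section{Counterexamples}

\subsection{The Heisenberg Groups}

The maps of Section 3 are still locally biLipschitz. In the Heisenberg groups $H_n$,
that conclusion fails as well.

\begin{teo}
There is a Lipschitz map of a closed ball of $H_n$ onto itself that is biLipschitz on
no open subset.
\end{teo}

\begin{proof}
Let $\theta$ be the standard contact form. Every smooth function $h$ equals
$\theta(\xi)$ for a unique contact field $\xi$. The matrix of $X\mapsto[X,\xi]$ on
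left-invariant horizontal fields is linear in the second horizontal derivatives of
$h$.

Let $h_0$ correspond to the generator of $t\mapsto\delta_{e^{-t}}$. It is homogeneous
of weight two. Put $h=\psi(\log\|x\|)h_0$, where $\|\cdot\|$ is a smooth homogeneous
norm. Here $0\le\psi\le1$, $\psi=1$ near $-\infty$, $\psi=0$ on $[0,\infty)$, and
$|\psi'|+|\psi''|\le\epsilon$. Along the flow, the logarithm of the length of a
horizontal vector has derivative at most $-\psi+C\epsilon$. So the time $T$ map is
$e^{C\epsilon T}$-Lipschitz. It has compact support and equals $\delta_{e^{-T}}$ near
the origin. By conjugation its support can be put in any ball.

Fix a ball $O$. Let $\mathcal Y$ be the uniform closure of the set of
contactomorphisms supported in $O$ with Lipschitz constant less than $2$. Every element
of $\mathcal Y$ is $2$-Lipschitz and maps $\overline O$ onto itself. For a ball
$O'\subset O$ and an integer $k\geq1$, consider the maps $F\in\mathcal Y$ such that
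$$d_{CC}(F(x),F(y))<d_{CC}(x,y)/k\quad\text{for some }x,y\in O'.$$
They form an open set. It is dense, as one sees by precomposing with the maps above,
taking first $T$ large and then $\epsilon$ small. Baire's theorem gives a map that lies
in all these sets as $O'$ runs through a countable base.
\end{proof}

\subsection{Domains Without Interior}

The results of \cite{M} are stated for open domains because Lipschitz extension
theorems were not available. For Corollary \ref{look}, openness is essential.

\begin{teo}
There are a Carnot group $G$ and an equiregular manifold $M'$, both of Hausdorff
dimension $10$, with the following properties. Almost all of $M'$ is covered by
countably many biLipschitz images of subsets of $G$, but every Lipschitz map from an
open subset of $G$ to $M'$ has null image.
\end{teo}

\begin{proof}
Let $G$ be the free Carnot group of rank two and step three, which is rigid. Let $M'$
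carry a distribution with growth vector $(2,3,5)$ whose Cartan quartic vanishes nowhere
\cite{Car}. The quartic is an invariant and vanishes on $G$, so no open subset of $M'$
is contactomorphic to an open subset of $G$. Corollary \ref{look} gives the second
property.

Every tangent group of $M'$ is isomorphic to $G$. Le Donne and Young \cite{LY} proved
that a manifold with constant tangent group $G$ is covered, up to a null set, by
countably many biLipschitz images of subsets of $G$. This is the first property.
\end{proof}

In particular, no biLipschitz map from a set of positive measure in $G$ into $M'$ has a
Lipschitz extension to an open set.

\end{document}
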